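\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=150mm,top=27mm,bottom=27mm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ext}{\mathcal E}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The sharp endpoint Strichartz estimate on the torus\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Strichartz estimate for the Schr\"odinger equation on $\T^d$ holds at the endpoint $p_d=2(d+2)/d$ with the optimal loss $(\log N)^{1/p_d}$, for every $d\ge1$. This confirms a conjecture of Deng, Fan, Guo, Guo and Luo. The estimate was known for $d\le2$, while for $d\ge3$ the known loss was $N^\epsilon$. The proof applies to all rational tori.
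\end{abstract}

\section{Introduction}
\subsection{Background and main results}

Let $d\ge1$, and let $q$ be a positive definite quadratic form in $d$ variables with integer coefficients. The model case is $q(n)=|n|^2$. For a finitely supported sequence $\aaa=(a_n)_{n\in\Z^d}$, put
\[
\Ext\aaa(x,t):=\sum_{n\in\Z^d}a_n\,e(n\cdot x+q(n)t),\qquad (x,t)\in\T^{d+1},
\]
where $e(s)=e^{2\pi is}$. Write $p_d=2(d+2)/d$ for the critical exponent.

\begin{theorem}\label{thm:main}
Let $N\ge2$, and let $\aaa$ be supported in $[-N,N]^d$. Then
\begin{equation}\label{eq:main}
\|\Ext\aaa\|_{L^{p_d}(\T^{d+1})}\lesssim(\log N)^{1/p_d}\|\aaa\|_{\ell^2},
\end{equation}
with a constant depending only on $d$ and $q$.
\end{theorem}

A flat torus is called rational if its Gram matrix is proportional to an integer matrix. After a linear change of variables, Theorem \ref{thm:main} takes the following form.

\begin{corollary}\label{cor:pde}
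On $\T^d$, and on every rational torus of dimension $d$,
\begin{equation}\label{eq:pde}
\|e^{it\Delta}P_{\le N}f\|_{L^{p_d}(\T^d\times[0,1])}\lesssim(\log N)^{1/p_d}\|f\|_{L^2(\T^d)}.
\end{equation}
\end{corollary}

\begin{remark}
The loss is optimal, by the major arc example of Bourgain \cite{Bo93}. Take $q(n)=|n|^2$ and $\aaa=\one_{[1,N]^d}$. For odd $k\le N^{1/2}$, $(s,k)=1$ and $b\in(\Z/k\Z)^d$, one has $|\Ext\aaa|\gtrsim(N^2/k)^{d/2}$ on a box of measure $\sim N^{-d-2}$ around $(b/k,s/k)$. These boxes are disjoint, so
\[
\|\Ext\aaa\|_{p_d}^{p_d}\gtrsim N^{d+2}\sum_{k\le N^{1/2},\ k\text{ odd}}\frac{\varphi(k)}{k^2}\gtrsim(\log N)\|\aaa\|_{\ell^2}^{p_d}.
\]
\end{remark}

Bourgain \cite{Bo93} conjectured that \eqref{eq:pde} holds with the loss $N^\epsilon$, and proved this for $d=1,2$. The conjecture was settled in all dimensions by the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD15}. For $p>p_d$ the scale-invariant estimate holds with no further loss \cite{BD15,KV16}.

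The exact loss at $p_d$ has been found in two cases. Herr and Kwak \cite{HK24} proved \eqref{eq:pde} on $\T^2$, using the Szemer\'edi--Trotter theorem. On $\T$, polylogarithmic bounds were obtained in \cite{GMW24,GLY23}. The sharp bound is due to Deng, Fan, Guo, Guo and Luo \cite{DFGGL26} and, independently, to Li and Yung \cite{LY26}. The estimate \eqref{eq:pde} for all $d$ is conjectured in the introduction of \cite{DFGGL26}. For $d\ge3$ the exponent $p_d$ is not an even integer, and to our knowledge no bound by a power of $\log N$ was known.

We also record what is not proved here. In their respective dimensions, \cite{DFGGL26,HK24,LY26} obtain bounds in terms of the cardinality of the support, and \cite{DFGGL26} obtains a weak-type bound without loss. We do not obtain these refinements. Nor does the endpoint argument apply to irrational tori; see \cite{LSW26,WX26} for progress on those when $d=2$.

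\subsection{Strategy of the proof of the main theorem}

We deduce the endpoint estimate from the subcritical estimates
\begin{equation}\label{eq:sub}
\|\Ext\aaa\|_{L^p(\T^{d+1})}\lesssim_p\|\aaa\|_{\ell^2},\qquad 2<p<p_d.
\end{equation}
No information about the growth of the constant as $p\to p_d$ is needed. Theorem \ref{thm:main} is the combination of two propositions.

\begin{proposition}\label{prop:endpoint}
If \eqref{eq:sub} holds for all $2<p<p_d$, then \eqref{eq:main} holds.
\end{proposition}

\begin{proposition}\label{prop:sub}
The estimate \eqref{eq:sub} holds for all $2<p<p_d$.
\end{proposition}

Proposition \ref{prop:endpoint} is the central step, and is proved in Section \ref{sec:endpoint}. By duality, $f=\Ext\aaa$ is the projection of a \emph{bounded} function $F$ to the paraboloid. The projection of $F$ to the paraboloid modulo a prime $\ell$ is then $O(\ell^{d/2})$. So the difference of the two projections is large wherever $|f|$ is much larger than $\ell^{d/2}$. Each frequency of $F$ occurs in this difference for few primes, because $\sum_{\ell\mid k}\log\ell\le\log|k|$ for $k\ne0$.

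The use of Gauss sums together with this inequality, with one dyadic range of primes for each level set, is taken from Lewko's work \cite{Le26} on the $\Lambda(4)$ constant of the squares. There the method gives the square of the optimal logarithm, and the optimal one is obtained by a further argument under GRH. Here the optimal logarithm comes from the bounded function $F$ and from the sparseness of the level sets modulo most primes (Lemma \ref{lem:sparse}).

The estimate \eqref{eq:sub} was also conjectured in \cite{Bo93}. For $d=1$ it is proved in \cite{DFGGL26}, and the corresponding decoupling inequality is due to Du \cite{Du26}. Since we have no reference to quote for $d\ge2$, we give a complete proof of Proposition \ref{prop:sub} in Sections \ref{sec:sub}--\ref{sec:keyIII}. It does not use \cite{BD15} or the multilinear Kakeya inequality.

\medskip
\noindent{\bf Notation.} We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The constant may depend on $d$, on $q$ and on fixed exponents, but never on a scale or a function. The measure of a set $U$ is $|U|$, and $B(z,R)$ is a Euclidean ball.

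\section{Proof of Proposition \ref{prop:endpoint}}\label{sec:endpoint}

Assume \eqref{eq:sub}. Let $f=\Ext\aaa$, where $\|\aaa\|_{\ell^2}=1$ and $\aaa$ is supported in $[-N,N]^d$. Put $L=\log N$. We may assume that $N$ is large in terms of $q$.

\subsection{Fourier projections modulo a prime}

Frequencies on $\T^{d+1}$ are written $(\xi,\eta)\in\Z^d\times\Z$. Let $\Pi$ be the Fourier projection to $\{\eta=q(\xi)\}$. For a prime $\ell$, let $\Pi_\ell$ be the Fourier projection to $\{\eta\equiv q(\xi)\bmod\ell\}$, and let $\Gamma_\ell=(\ell^{-1}\Z/\Z)^{d+1}$.

\begin{lemma}\label{lem:gauss}
Let $\ell$ be an odd prime modulo which $q$ is nondegenerate.
\begin{enumerate}
\item[(1)] $\|\Pi_\ell g\|_\infty\le2\ell^{d/2}\|g\|_\infty$.
\item[(2)] If $Z$ is a union of cosets of $\Gamma_\ell$, then $\Pi_\ell(\one_Zg)=\one_Z\Pi_\ell g$.
\item[(3)] If $V$ has at most $\ell^{d/2}$ points in each coset of $\Gamma_\ell$, then $\|\Pi_\ell g\|_{L^2(V)}^2\le2\ell^{-1}\|g\|_2^2$.
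\end{enumerate}
\end{lemma}

\begin{proof}
The multiplier of $\Pi_\ell$ is $\ell^{-1}\sum_{s\bmod\ell}e(s(\eta-q(\xi))/\ell)$. For $s\ne0$, the Fourier coefficients of $\xi\mapsto e(-sq(\xi)/\ell)$ on $(\Z/\ell\Z)^d$ are normalized Gauss sums, of modulus $\ell^{-d/2}$. Hence
\[
\Pi_\ell g(z)=\ell^{-1}g(z)+\sum_{y\in\Gamma_\ell}k_\ell(y)g(z+y),\qquad|k_\ell|\le\ell^{-d/2-1}.
\]
This gives (1) and (2). Schur's test on each coset shows that $\one_V\Pi_\ell\one_V$ has norm at most $2/\ell$, which gives (3). This last step is the finite field Stein--Tomas argument of \cite{MT04}.
\end{proof}

\begin{lemma}\label{lem:primes}
For $g\in H^1(\T^{d+1})$,
\[
\sum_{\ell\text{ prime}}(\log\ell)\,\|(\Pi_\ell-\Pi)g\|_2^2\lesssim L\|g\|_2^2+N^{-20}\|\nabla g\|_2^2.
\]
\end{lemma}

\begin{proof}
Apply Plancherel's theorem. Only frequencies $\zeta=(\xi,\eta)$ with $\eta\ne q(\xi)$ occur on the left, and each has weight
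\[
\sum_{\ell\mid\eta-q(\xi)}\log\ell\le\log|\eta-q(\xi)|\lesssim\log(2+|\zeta|)\lesssim L+N^{-20}|\zeta|^2.\qedhere
\]
\end{proof}

The next lemma is the classical dual form of the $\Lambda(2)$ property; see \cite{Ru60}.

\begin{lemma}\label{lem:lift}
There is a function $F$ with $\Pi F=f$, $\|F\|_\infty\le C_0$ and $\|\nabla F\|_2\lesssim N^2$, where $C_0$ depends only on $d$ and $q$.
\end{lemma}

\begin{proof}
By \eqref{eq:sub} and H\"older's inequality, $\|g\|_2\lesssim\|g\|_1$ for every trigonometric polynomial $g=\Pi g$. By the Hahn--Banach theorem, $g\mapsto\langle g,f\rangle$ extends to a functional of norm $O(1)$ on $L^1$. This gives $F_0$ with $\|F_0\|_\infty\lesssim1$ and $\Pi F_0=f$. Convolve $F_0$ with a de la Vall\'ee Poussin kernel of degree $O(N^2)$ whose Fourier transform equals $1$ on the spectrum of $f$.
\end{proof}

\subsection{Reduction of the proof of Proposition \ref{prop:endpoint}}

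For dyadic $P\ge1$, let
\[
U_P:=\{|f|\ge C_1P^{d/2}\},\qquad C_1:=2^{d/2+1}C_0+1.
\]
This set is empty unless $P\lesssim N$. Since $dp_d/2=d+2$, it suffices to prove
\begin{equation}\label{eq:goal}
\sum_PP^{d+2}|U_P|\lesssim L.
\end{equation}
By \eqref{eq:sub}, for every $\epsilon>0$,
\begin{equation}\label{eq:UP}
P^{d+2}|U_P|\lesssim_\epsilon P^\epsilon.
\end{equation}
So the terms with $P\le L^{100}$ contribute $O(L)$ to \eqref{eq:goal}. For the other terms we need the following lemma.

\begin{lemma}\label{lem:sparse}
Let $L^{100}<P\lesssim N$. For a prime $\ell$, let $Z_\ell$ be the union of the cosets of $\Gamma_\ell$ that contain more than $\ell^{d/2}$ points of $U_P$. Then, for at least half of the primes $\ell\in(P,2P]$,
\[
P^{d+2}|U_P\cap Z_\ell|\lesssim P^{-1/50}.
\]
\end{lemma}

Assume this for the moment, and let $\ell$ be one of these primes. Since $N$ is large, Lemma \ref{lem:gauss} applies to $\ell$. Put
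\[
g_\ell:=(\Pi_\ell-\Pi)F=\Pi_\ell F-f.
\]
By Lemma \ref{lem:gauss}(1) and the choice of $C_1$, we have $|g_\ell|\ge P^{d/2}$ on $U_P$. Also $\Pi_\ell g_\ell=g_\ell$, so Lemma \ref{lem:gauss}(3) gives $P^d|U_P\setminus Z_\ell|\le2P^{-1}\|g_\ell\|_2^2$. Therefore
\[
P^{d+2}|U_P|\lesssim P\|g_\ell\|_2^2+P^{-1/50}.
\]
There are $\gtrsim P/\log P$ such primes. Averaging over them yields
\[
P^{d+2}|U_P|\lesssim\sum_{P<\ell\le2P}(\log\ell)\,\|(\Pi_\ell-\Pi)F\|_2^2+P^{-1/50}.
\]
The function $F$ does not depend on $P$, and the ranges of primes are disjoint. Summing in $P$ and applying Lemma \ref{lem:primes} to $F$ proves \eqref{eq:goal}.

\subsection{Proof of Lemma \ref{lem:sparse}}

Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. For $1\le R\le P$, put $f_R:=f\,\chi(R^{-d/2}|f|)$. Then $\|\nabla f_R\|_2\lesssim N^2$. By \eqref{eq:sub} and its dual form, for $2<p<p_d$,
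\[
\|f_R\|_2^2\lesssim R^{-d(p-2)/2},\qquad\|\Pi f_R\|_2\lesssim\|f_R\|_{p'}\lesssim R^{-d(p-2)/2}.
\]
The exponent $d(p-2)/2$ tends to $2$ as $p\to p_d$. By Lemma \ref{lem:primes} and Markov's inequality, at least three quarters of the primes $\ell\in(P,2P]$ therefore satisfy
\[
\|\Pi_\ell f_R\|_2^2=\|\Pi f_R\|_2^2+\|(\Pi_\ell-\Pi)f_R\|_2^2\lesssim_\epsilon P^\epsilon\big(R^{-4}+LP^{-1}R^{-2}\big).
\]
We use this for $R=P$ and for $R=R_0:=P^{2/5}$. Since $L\le P^{1/100}$, at least half of the primes satisfy both
\begin{equation}\label{eq:goodprime}
\|\Pi_\ell f_P\|_2^2\lesssim P^{-3+1/100+\epsilon}\qquad\text{and}\qquad\|\Pi_\ell f_{R_0}\|_2^2\lesssim P^{-8/5+\epsilon}.
\end{equation}

Fix such a prime and write $Z=Z_\ell$. By the definition of $Z$ and \eqref{eq:UP},
\[
|Z|\le\ell^{d/2+1}|U_P|\lesssim P^{-1-d/2+\epsilon}.
\]
Since $\Pi_\ell f=f$, Lemma \ref{lem:gauss}(2) gives $\one_Zf=\Pi_\ell(\one_Z(f-f_{R_0}))+\one_Z\Pi_\ell f_{R_0}$. As $|f-f_{R_0}|\le P^{d/5}$, we obtain
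\[
\|\one_Zf\|_2^2\lesssim P^{2d/5}|Z|+P^{-8/5+\epsilon}\lesssim P^{-11/10+\epsilon}.
\]
Finally, $f\overline{f_P}\ge P^d\one_{U_P}$ and $\Pi_\ell(\one_Zf)=\one_Zf$. Hence, by \eqref{eq:goodprime},
\[
P^d|U_P\cap Z|\le\langle\one_Zf,f_P\rangle=\langle\one_Zf,\Pi_\ell f_P\rangle\lesssim P^{-2-1/20+1/200+\epsilon}.
\]
Taking $\epsilon=1/100$ proves Lemma \ref{lem:sparse}, and with it Proposition \ref{prop:endpoint}.\qed

\section{Proof of Proposition \ref{prop:sub}}\label{sec:sub}

We prove a decoupling inequality without loss by induction on $d$. The main point is to measure a family of caps by the number $M$ of hyperplanes needed to meet all of them, rather than by their size. The induction hypothesis gives a loss $M^{O(1)}$. We improve this to $M^\epsilon$ by studying near-extremal examples, and then remove the $M^\epsilon$ by a high-low argument.

Several ideas come from earlier work. Induction on the dimension, combined with an argument that improves a hypothetical positive exponent, is the scheme of \cite{BD15}. Combining two transversal caps with lower-dimensional decoupling follows the spirit of \cite{GLYZ21}. The localization in Lemma \ref{lem:density} is modelled on the refined decoupling theorem of \cite{GIOW20}, and Lemma \ref{lem:highlow} is a form of the high-low method of \cite{GMW24}. For related estimates that are independent of the diameter, see \cite{CDW26,JW26}.

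\subsection{A decoupling inequality}

We now work on $\R^d\times\R$, with points $z=(x,t)$ and frequencies $(\xi,\eta)$. Frequency cubes are closed dyadic cubes in $\R^d$, and scales are powers of $2$. Fix $K\ge2d+2$. For a cube $\theta$ with centre $\xi_\theta$ and side $\delta$, put
\[
\|z\|_\theta:=\delta|x+2t\xi_\theta|+\delta^2|t|,\qquad w_\theta(z):=c_K\delta^{d+2}(1+\|z\|_\theta)^{-K},\qquad[f]_\theta:=|f|^2*w_\theta,
\]
where $c_K$ is chosen so that $\int w_\theta=1$. Note that $[f]_\theta^{1/2}$ is subadditive in $f$. We call $f\in L^2$ \emph{adapted} to $\theta$ if, on the support of $\widehat f$,
\[
|\xi-\xi_\theta|\le4d\delta,\qquad\big|\eta-2\xi_\theta\cdot\xi+|\xi_\theta|^2\big|\le(4d\delta)^2.
\]
A function adapted to a proper subcube of $\theta$ satisfies these conditions with $3d$ in place of $4d$.

A \emph{family} consists of a cube $Q$ (the \emph{root}), distinct subcubes $\theta$ of a common side $\delta$ (the \emph{leaves}), and nonzero functions $f_\theta$ adapted to them. We write
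\[
f=\sum_\theta f_\theta,\qquad G=\sum_\theta[f_\theta]_\theta,
\]
and $f_\tau$, $G_\tau$ for the same sums restricted to $\theta\subset\tau$. A \emph{$\rho$-ancestor} is a cube of side $\rho$ containing a leaf. Parabolic rescaling preserves these notions, and allows us to take $Q=[0,1]^d$, the \emph{unit root}.

We record four standard facts. First, if $f$ is adapted to $\theta$, then
\begin{equation}\label{eq:lc}
|f|^2\lesssim[f]_\theta,\qquad[f]_\theta(z+y)\le(1+\|y\|_\theta)^K[f]_\theta(z).
\end{equation}
The second inequality holds for the convolution of $w_\theta$ with any nonnegative function. When $\theta\subset[0,1]^d$, such a convolution is thus essentially constant on balls of radius $1/\delta$.

Second, let $\theta\subset\tau$ have side ratio $s\le1$. Then $\|y\|_\theta\lesssim s\|y\|_\tau$, and so
\begin{equation}\label{eq:w}
w_\tau(y)\lesssim s^{K-d-2}w_\theta(y)\quad\text{if }\|y\|_\tau\gtrsim s^{-1},\qquad\qquad w_\tau*w_\theta\lesssim w_\theta.
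\end{equation}
To get the last bound at a point $z$ with $\|z\|_\theta\ge2$, split $\int w_\tau(y)w_\theta(z-y)\,dy$ according to whether $\|y\|_\theta\le\|z\|_\theta/2$.

Third, for a family with unit root, local orthogonality gives
\begin{equation}\label{eq:lo}
\int_{B(z,1/\delta)}[f]_Q\lesssim\delta^{-d-1}G(z).
\end{equation}
Indeed, Plancherel's theorem and \eqref{eq:lc} give this with $|f|^2$ on the left, and one then convolves with $w_Q$ and uses \eqref{eq:w}.

Fourth, fix a Schwartz function $\psi\ge0$ with integral $1$ and Fourier support in $B(0,1/4)$. Let $\psi_\theta(x,t)=\delta^{d+2}\psi(\delta(x+2t\xi_\theta),\delta^2t)$. For $f$ adapted to $\theta$ and a set $W$, put $f^W:=f\cdot(\one_W*\psi_\theta)$. By \eqref{eq:lc} and \eqref{eq:w},
\begin{equation}\label{eq:cut}
|f^W|\le|f|,\qquad|f^W|^2+[f^W]_\theta\lesssim([f]_\theta\one_W)*w_\theta.
\end{equation}
If $f$ is a sum of functions adapted to proper subcubes of $\theta$, then $f^W$ is adapted to $\theta$, with room to spare.

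Put $r_d=p_d/2=1+2/d$ and $r_0=\infty$.

\begin{proposition}\label{prop:dec}
Let $1<r<r_d$. There is $\sigma>0$ such that, for every family and every $A\ge1$,
\begin{equation}\label{eq:dec}
|f|^2\lesssim AG+E\quad\text{for some $E\ge0$ with}\quad\|E\|_r\lesssim A^{-\sigma}\sum_\theta\|f_\theta\|_{2r}^2.
\end{equation}
In particular, $\|f\|_{2r}^2\lesssim\sum_\theta\|f_\theta\|_{2r}^2$.
\end{proposition}

The last assertion follows from \eqref{eq:dec} because $\|G\|_r\le\sum\|f_\theta\|_{2r}^2$.

\begin{proof}[Proof of Proposition \ref{prop:sub}]
Write $q(n)=|\Phi n|^2$ with $\Phi$ linear. Choose $\delta$ so small that the points $\Phi n$ lie in distinct cubes of side $\delta$. Let $\phi\ne0$ be a Schwartz function with compact Fourier support. For large $R$, the functions $a_ne(\Phi n\cdot x+q(n)t)\phi(z/R)$ are adapted to these cubes. After a Galilean transformation they have a common root. Apply Proposition \ref{prop:dec} with $2r=p$, divide by $R^{2(d+1)/p}$, and let $R\to\infty$.
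\end{proof}

\subsection{Reduction to a key level set estimate}

From now on, if $d\ge2$, we assume Proposition \ref{prop:dec} in dimension $d-1$, for every admissible $K$.

\begin{lemma}\label{lem:slab}
Let $1<r<r_{d-1}$. Then \eqref{eq:dec} holds, with some $\sigma=\sigma(r)>0$, for all families whose leaves have centres within $d\delta$ of a hyperplane.
\end{lemma}

\begin{proof}
If $d=1$, there are $O(1)$ leaves and $|f|^2\lesssim G$. Let $d\ge2$. Adaptedness and $w_\theta$ depend only on the centre and the side of $\theta$. So, after a rotation and a Galilean transformation, we may assume that the hyperplane is $\xi_d=0$.

Fix $x_d$. Since $|\xi_d|\lesssim\delta$ on the Fourier support of $f_\theta$, the slice $f_\theta(\cdot,x_d,\cdot)$ is adapted to a cube $\theta'\subset\R^{d-1}$ of side $C\delta$ containing the projection of $\xi_\theta$. Each $\theta'$ arises from $O(1)$ leaves. Apply the induction hypothesis, with $K+d+1$ in place of $K$. By \eqref{eq:lc}, the resulting square function is $O(G)$. Now take the $L^r$ norm of the error in $x_d$ and use Minkowski's inequality.
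\end{proof}

A set of cubes has \emph{complexity} at most $M$ if there are at most $M$ affine hyperplanes such that every cube meets one of them. The complexity of a family is that of its leaves. A \emph{configuration} is a family, together with numbers $u,\lambda,\mu>0$ and a set $U$ (its \emph{level set}), such that
\[
\sum_\theta\|f_\theta\|_\infty^2\le1,\qquad\sum_\theta\|f_\theta\|_2^2\le u,\qquad[f]_Q\ge\lambda\ \text{ and }\ G\le\mu\ \text{ on }U.
\]
In a configuration, $G\le1$ and $\sum\|f_\theta\|_{2r}^2\le u^{1/r}$. Define
\[
\RR_{r,c}:=|U|\lambda^r\mu^{-c}u^{-1},\qquad D_{r,c}(M):=\sup\RR_{r,c},
\]
where the supremum runs over configurations of complexity at most $M$. By homogeneity, a family of complexity at most $M$ with $\sum\|f_\theta\|_\infty^2\le S$ and $\sum\|f_\theta\|_2^2\le Su$ satisfies
\begin{equation}\label{eq:hom}
|\{[f]_Q\ge\lambda,\ G\le\mu\}|\le D_{r,c}(M)\,S^{r-c}\lambda^{-r}\mu^cu.
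\end{equation}

Fix $r_*\in(1,r_{d-1})$ and put $c_*=r_*\sigma(r_*)$. Let $\OO$ be the interior of the convex hull of $(1,r_{d-1})\times\{0\}$ and the point $(r_*+c_*,c_*)$. On $\OO$ we have $c>0$ and $r-c>1$. For every compact $I\subset(1,r_{d-1})$, the set $\OO$ contains $I\times\{c\}$ for all small $c>0$.

Suppose that $G$ and $u$ come from a configuration, and that a function $H\ge0$ satisfies the conclusion of Lemma \ref{lem:slab} in place of $|f|^2$, for all $1<r<r_{d-1}$. Then, for all $\lambda,\mu>0$,
\begin{equation}\label{eq:slablevel}
|\{H\ge\lambda,\ G\le\mu\}|\lesssim\lambda^{-r}\mu^cu,\qquad(r,c)\in\OO.
\end{equation}
Indeed, Chebyshev's inequality gives this at the points $(r,0)$. Taking $A\sim\max(1,\lambda/\mu)$, with a suitable constant, gives it at $(r_*+c_*,c_*)$. The general case is a geometric mean of these.

If the complexity is at most $M$, divide the leaves into at most $M$ classes, one for each hyperplane. Cauchy--Schwarz, Lemma \ref{lem:slab} and \eqref{eq:w} show that $H=M^{-1}[f]_Q$ is admissible above. Hence, for $(r,c)\in\OO$ with $r<r_{d-1}$ in the second inequality,
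\begin{equation}\label{eq:crude}
D_{r,c}(M)\lesssim M^r,\qquad\|f\|_{2r}^2\lesssim M\sum_\theta\|f_\theta\|_{2r}^2.
\end{equation}
The key level set estimate improves the first of these bounds.

\begin{proposition}\label{prop:level}
If $(r,c)\in\OO$ and $r<r_d$, then $D_{r,c}(M)\lesssim_\epsilon M^\epsilon$ for every $\epsilon>0$.
\end{proposition}

We now deduce Proposition \ref{prop:dec} from it, by means of two lemmas.

\begin{lemma}\label{lem:Meps}
Assume Proposition \ref{prop:level}, and let $1<r<r_d$. There is $\sigma>0$ such that \eqref{eq:dec} holds for families of complexity at most $M$, with an extra factor $C_\epsilon M^\epsilon$ in the bound for $\|E\|_r$.
\end{lemma}

\begin{proof}
Merge the leaves into their parents, enlarging the root if necessary. This increases $G$ and $\sum\|f_\theta\|_{2r}^2$ by at most a constant factor, and makes the cutoffs $f_\theta^W$ adapted. Put $\pi_\theta=\|f_\theta\|_{2r}^2$ and normalize $\sum\pi_\theta=1$. For $k\in\Z$, let
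\[
W_{\theta,k}=\{2^k\pi_\theta\le[f_\theta]_\theta<2^{k+1}\pi_\theta\},\qquad f_k=\sum_\theta f_\theta^{W_{\theta,k}},\qquad u_k=\sum_\theta\pi_\theta|W_{\theta,k}|.
\]
Then $f=\sum f_k$ and $\sum2^{kr}u_k\le1$. By \eqref{eq:cut}, we may apply \eqref{eq:hom} to $f_k$ with $S=C2^k$ and $u=u_k$, and the square function of $f_k$ is at most $G$.

Let $V_j=\{2^j\le[f]_Q<2^{j+1},\ [f]_Q\ge AG\}$. At each point of $V_j$, some $k$ satisfies $[f_k]_Q\gtrsim2^j(1+|j-k|)^{-4}$. Choose $c,\epsilon_0>0$ so small that Proposition \ref{prop:level} applies at both points $(r+c\pm\epsilon_0,c)$. Using the better of the two for each $k$, we get
\[
2^{jr}|V_j|\lesssim M^\epsilon A^{-c}\sum_k(1+|j-k|)^C\,2^{-\epsilon_0|j-k|}\,2^{kr}u_k.
\]
Sum in $j$, and take $E=[f]_Q\one_{\bigcup V_j}$.
\end{proof}

The second lemma does not depend on Proposition \ref{prop:level}. Here and below we use the fact that the cubes of side $\rho$ within $O(\rho)$ of a hyperplane have complexity $O(1)$.

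\begin{lemma}\label{lem:highlow}
Let $1<r<\infty$. There is $\sigma>0$ with the following property. Suppose that the $\rho$-ancestors $\tau$ of a family carry weights $\pi_\tau>0$ with $\sum\pi_\tau\le2$, and that
\[
\|f_\tau\|_{2r}^2+\sum_{\theta\subset\tau}\|f_\theta\|_{2r}^2\le\pi_\tau Y.
\]
Suppose that the cubes $\tau$ meeting any one hyperplane have total weight at most $\alpha$. Then
\[
\sum_\tau[f_\tau]_\tau\lesssim G+E,\qquad\|E\|_r\lesssim\alpha^\sigma Y.
\]
\end{lemma}

\begin{proof}
Let $b_\tau$ be the sum of $f_\theta\overline{f_{\theta'}}$ over $\theta,\theta'\subset\tau$ with $|\xi_\theta-\xi_{\theta'}|\ge10d\delta$. Then $\big||f_\tau|^2-b_\tau\big|\lesssim G_\tau$. Hence $\|b_\tau\|_r\lesssim\pi_\tau Y$, and by \eqref{eq:w} we may take $E=|\sum_\tau b_\tau*w_\tau|$.

A frequency of $b_\tau$ has the form $(\xi,\eta)=(\xi_1-\xi_2,|\xi_1|^2-|\xi_2|^2+O(\delta^2))$, with $|\xi|\ge\delta$ and $|\xi_i-\xi_\tau|\lesssim\rho$. Thus $|\eta-2\xi_\tau\cdot\xi|\le C\rho|\xi|$. Take $\phi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and let $T_\tau$ have the multiplier
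\[
\phi\Big(\frac{\eta-2\xi_\tau\cdot\xi}{C\rho|\xi|}\Big).
\]
Then $T_\tau b_\tau=b_\tau$. These multipliers arise from the Mikhlin multiplier $\phi(\eta/|\xi|)$ by linear changes of variables. So the map $(g_\tau)\mapsto\sum\pi_\tau T_\tau g_\tau$ has norm $O_s(1)$ from $L^s(\pi\otimes dz)$ to $L^s$, for $1<s<\infty$.

At a fixed frequency, the multiplier of $T_\tau$ vanishes unless $\xi_\tau$ is within $O(\rho)$ of a certain hyperplane. By Cauchy--Schwarz and Plancherel's theorem, the norm for $s=2$ is therefore $O(\alpha^{1/2})$. Interpolate, and apply the result to $g_\tau=\pi_\tau^{-1}b_\tau*w_\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}, assuming Proposition \ref{prop:level}]
Fix $\delta$, and let $\mathcal K<\infty$ be the best constant in $\|f\|_{2r}^2\le\mathcal K\sum\|f_\theta\|_{2r}^2$ for families with unit root and leaves of side $\delta$. Take such a family, give $\theta$ the weight $\|f_\theta\|_{2r}^2$, and normalize the total weight to $1$. Let $\sigma\in(0,1]$ be admissible in both lemmas above, and let $M\ge1$.

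We label the leaves by scales. For $\rho=\delta,2\delta,\dots,1$ in turn, repeat the following step as long as possible: if there is a hyperplane such that the unlabelled leaves whose $\rho$-ancestors meet it have total weight at least $1/M$, give those leaves the label $\rho$. At the end, give all remaining leaves the label $1$. The step is performed at most $M$ times, and we have:
\begin{enumerate}
\item[(i)] the $\rho$-ancestors of the leaves with label at most $\rho$ have complexity at most $M$;
\item[(ii)] if $\rho>\delta$, the leaves with label at least $\rho$ whose $\rho$-ancestors meet a given hyperplane have total weight $O(1/M)$.
\end{enumerate}
Property (ii) follows from the stopping condition at the scale $\rho/2$.

Let $f_0$ be the sum over the leaves with label $\delta$. Every other leaf has weight less than $1/M$. For a parameter $1\le J\le M$, order these other leaves by increasing label, and cut them into $O(J)$ consecutive groups of weight at most $1/J$. If $f_1,f_2,\dots$ are the corresponding sums, then
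\begin{equation}\label{eq:groups}
|f|^2\lesssim|f_0|^2+\max_{k\ge1}|f_k|^2+J^2\sum_{1\le k<k'}\min(|f_k|^2,|f_{k'}|^2).
\end{equation}
Lemma \ref{lem:Meps}, with $A=M$, handles $f_0$. The second term has $L^r$ norm at most $(\sum\|f_k\|_{2r}^{2r})^{1/r}\lesssim J^{1/r-1}\mathcal K$.

Fix $k<k'$, and let $\rho>\delta$ be the largest label in group $k$. Put $S=\sum[(f_k)_\tau]_\tau$ and $S'=\sum[(f_{k'})_\tau]_\tau$, with sums over $\rho$-ancestors. Then $\|S\|_r\le\mathcal K$. Let $A_2=M^{\sigma/2}$ and $A_1=A_2^{1/(2r)}$. By (i), (ii) and the two lemmas,
\begin{align*}
|f_k|^2&\lesssim A_1S+E_1,&\|E_1\|_r&\lesssim M^\epsilon A_1^{-\sigma}\mathcal K,\\
S'&\lesssim G+E_2,&\|E_2\|_r&\lesssim M^{-\sigma}\mathcal K.
\end{align*}
Both $S$ and $S'$ are essentially constant on balls of radius $1/\rho$. By \eqref{eq:lo}, the set $Z=\{|f_{k'}|^2>A_2S'\}$ has density $O(1/A_2)$ in each such ball. Hence $\|S\one_Z\|_r\lesssim A_2^{-1/r}\mathcal K$. Using $f_k$ on $Z$ and $f_{k'}$ off $Z$, we find
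\[
\min(|f_k|^2,|f_{k'}|^2)\lesssim A_2G+\big(A_2E_2+E_1+A_1S\one_Z\big).
\]
For small $\epsilon$, the bracket has $L^r$ norm $O(M^{-\sigma_1}\mathcal K)$, where $\sigma_1=\sigma^2/(8r)$.

Take $J=M^{\sigma_1/8}$. Then \eqref{eq:groups} gives, for some $\sigma_2>0$,
\[
|f|^2\lesssim MG+E,\qquad\|E\|_r\lesssim M^{-\sigma_2}\mathcal K,
\]
with constants independent of $\delta$ and $M$. Thus $\mathcal K\lesssim M+M^{-\sigma_2}\mathcal K$, and a large fixed $M$ shows that $\mathcal K\lesssim1$. Taking $M=A$ now gives \eqref{eq:dec}.
\end{proof}

\subsection{Extremal sequences}

It remains to prove Proposition \ref{prop:level}. By \eqref{eq:crude}, the function
\[
\gamma(r,c):=\limsup_{M\to\infty}\frac{\log D_{r,c}(M)}{\log M}
\]
is finite on $\OO$. It is nonnegative and convex, hence continuous and differentiable almost everywhere. Suppose that Proposition \ref{prop:level} fails. Then we can fix, for the rest of the paper, a point $(r,c)\in\OO$ of differentiability with $r<r_d$ and $\gamma:=\gamma(r,c)>0$. At this point, put
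\[
h:=\partial_r\gamma,\qquad\nu:=\partial_c\gamma,\qquad v:=rh+c\nu-\gamma,\qquad m:=v-h.
\]

All objects below depend on a parameter $M$ that tends to infinity along a sequence, and we pass to subsequences freely. We write $A\lessapprox B$ for $A\le M^{o(1)}B$, uniformly in the cubes involved, and $A\approx B$ if $A\lessapprox B\lessapprox A$. A sequence of configurations is \emph{extremal of length $T\ge0$} if its complexity is $\lessapprox M^T$ and $\RR_{r,c}\gtrapprox M^{\gamma T}$. By the definition of $\gamma$, there is an extremal sequence of length $1$.

An extremal sequence satisfies $\RR_{r',c'}\lessapprox M^{\gamma(r',c')T}$ for every $(r',c')\in\OO$. Divide by $\RR_{r,c}$ and let $(r',c')\to(r,c)$ along the coordinate directions. This gives
\begin{equation}\label{eq:rates}
\lambda\approx M^{hT},\qquad\mu\approx M^{-\nu T},\qquad u\approx M^{vT}|U|.
\end{equation}
Since $\mu$ can be replaced by $\min(\mu,1)$, we have $\nu\ge0$. Plancherel's theorem gives $\lambda|U|\lesssim u$, so $m\ge0$. Since $c<r-1$, we also have $(r-1)(h+\nu)\ge\gamma+m$. Therefore
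\begin{equation}\label{eq:positive}
v+\nu\ge h+\nu>0.
\end{equation}

Extremality survives the replacement of $U$ by a subset of measure $\approx|U|$. If the leaves are divided into $\lessapprox1$ classes, then one class, with such a subset of $U$, is extremal of the same length. We call this \emph{pigeonholing}.

\begin{lemma}\label{lem:ball}
Consider an extremal sequence of length $T$ with unit root and leaves of side $\delta$. Write $U^+=U+B(0,1/\delta)$.
\begin{enumerate}
\item[(1)] $|U^+|\gtrapprox M^{(h+\nu)T}|U|$.
\item[(2)] After removing at most half of $U$, we have $G\gtrapprox M^{-\nu T}$ on $U^+$, and $|U^+|\lessapprox M^{(v+\nu)T}|U|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing \eqref{eq:lo} over a maximal $1/\delta$-separated subset of $U$ gives $\lambda|U|\lesssim\mu|U^+|$, which is (1). By \eqref{eq:hom} and extremality, the part of $U$ where $G\le\mu/J$ has measure $\lessapprox J^{-c}|U|$. This is at most $|U|/2$ for a suitable $J\approx1$. Now (2) follows from \eqref{eq:lc} and $\int G\le u$.
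\end{proof}

Mark a fixed number of scales between the side of the root and the side of the leaves. A \emph{clock} assigns a number $X(\rho)$, independent of $M$, to each marked scale, the number $0$ to the root, and the number $T$ to the leaves. We require that $X$ does not decrease as the scale decreases, and that for any two of these scales $\rho\ge\rho'$,
\begin{equation}\label{eq:clock}
\text{the $\rho'$-ancestors inside each $\rho$-ancestor have complexity}\lessapprox M^{X(\rho')-X(\rho)}.
\end{equation}

Clocks come from the $\epsilon$-net theorem of Haussler and Welzl \cite{HW87}, in the following form. \emph{If $\HH$ is a finite set of hyperplanes in $\R^d$ and $J\ge2$, then the cubes that meet at least $\#\HH/J$ members of $\HH$ have complexity $O_d(J\log J)$.} The theorem applies because meeting a given cube is a Boolean combination of $2^{d+1}$ linear inequalities in the coefficients of the hyperplane, so the VC dimension is $O_d(1)$.

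Fix an extremal sequence of length $1$ with unit root. Fix also a set $\HH$ of $M$ hyperplanes that all meet the root, such that every leaf meets one of them. We call this sequence, or any extremal subfamily of it, the \emph{basic sequence}. Let $\mathcal N(\tau)$ be the number of members of $\HH$ that meet $\tau$. Given marked scales, we may pigeonhole so that
\begin{equation}\label{eq:count}
\mathcal N(\tau)\approx M^{1-X(\rho)}\quad\text{for all $\rho$-ancestors $\tau$ and all marked $\rho$}.
\end{equation}
The $\epsilon$-net theorem, applied to the members of $\HH$ that meet a given ancestor, shows that $X$ is a clock. We always use this clock on the basic sequence. Marking further scales does not change the values already fixed.

The \emph{weight} of a leaf of a configuration is $\pi_\theta:=\|f_\theta\|_\infty^2+u^{-1}\|f_\theta\|_2^2$. Put $\pi_\tau=\sum_{\theta\subset\tau}\pi_\theta$, so that $\pi_Q\le2$. The next lemma cuts an extremal sequence into two at a marked scale.

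\begin{lemma}\label{lem:split}
Consider an extremal sequence of length $T$ with a clock. Let $\rho>\delta$ be marked, and put $X=X(\rho)$. There are numbers
\[
a\approx M^{h(T-X)},\qquad b\approx M^{-\nu(T-X)},\qquad u_1\approx M^{-v(T-X)}u,
\]
a nonempty set $\mathcal T$ of $\rho$-ancestors, and sets $W_\tau$ for $\tau\in\mathcal T$, with the following properties.
\begin{enumerate}
\item[(1)] We have $|W_\tau|\sim u_1$, and $[f_\tau]_\tau\sim a\pi_\tau$, $G_\tau\sim b\pi_\tau$ on $W_\tau$. For any choice of $\tau\in\mathcal T$, the family $(\pi_\tau^{-1/2}f_\theta)_{\theta\subset\tau}$, with root $\tau$ and level set $W_\tau$, is extremal of length $T-X$. We call it a \emph{lower part}.
\item[(2)] The functions $F_\tau:=(Ca)^{-1/2}f_\tau^{W_\tau}$ satisfy $\|F_\tau\|_\infty^2\le\pi_\tau/2$, $\|F_\tau\|_2^2\le\pi_\tau u_1/2$, and
\begin{equation}\label{eq:Ftau}
[F_\tau]_\tau\lesssim\pi_\tau\one_{W_\tau}*w_\tau,\qquad[F_\tau]_\tau\lesssim b^{-1}G_\tau.
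\end{equation}
With root $Q$, parameters $u_1$, $\lambda_1\approx\lambda/a$, $\mu_1\sim\mu/b$, and a level set $U_1\subset U$ with $|U_1|\approx|U|$, they form an extremal sequence of length $X$. We call it the \emph{upper part}.
\item[(3)] Every $\rho$-ancestor satisfies $\|f_\tau\|_{2r}^{2r}\lessapprox\pi_\tau^rM^{\gamma(T-X)}u$.
\end{enumerate}
Both parts inherit the clock, with $X$ subtracted in the case of a lower part.
\end{lemma}

\begin{proof}
For dyadic $a,b$, let $W_\tau^{a,b}$ be the set where $[f_\tau]_\tau/\pi_\tau\in[a,2a)$ and $G_\tau/\pi_\tau\in[b,2b)$. It is empty unless $b\le1$. Applying \eqref{eq:hom} and \eqref{eq:crude} at $(r\pm\epsilon_0,c)$, for a small fixed $\epsilon_0$, gives
\begin{equation}\label{eq:tails}
a^r|W_\tau^{a,b}|\lesssim M^C\min(a,a^{-1})^{\epsilon_0}b^cu.
\end{equation}
By \eqref{eq:hom} and \eqref{eq:clock}, the left side is also $\lessapprox M^{\gamma(T-X)}u$. Summing the smaller of the two bounds over $a,b$ proves (3).

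Let $C'$ be a large constant. Discard the pieces $f_\tau^W$, $W=W_\tau^{a,b}$, for which $a^r|W|\le M^{-C'}u$. By \eqref{eq:cut}, $\|f_\tau^W\|_{2r}^{2r}\lesssim\pi_\tau^ra^r|W|$. By \eqref{eq:tails} and the second bound in \eqref{eq:crude}, the sum $f'$ of all discarded pieces satisfies $\|f'\|_{2r}^{2r}\lesssim M^{C-C'}u$, with $C$ independent of $C'$. In view of \eqref{eq:rates}, for large $C'$ we have $[f']_Q\le\lambda/4$ on half of $U$.

For the remaining pieces, \eqref{eq:tails} confines $a$, $b$ and $|W_\tau^{a,b}|/u$ between two fixed powers of $M$. So there are $O((\log M)^3)$ dyadic possibilities for $(a,b,|W_\tau^{a,b}|)$. For one of them, say $(a,b,u_1)$, the sum $f''$ of the corresponding pieces satisfies $[f'']_Q\gtrapprox\lambda$ on a set $U_1\subset U$ with $|U_1|\approx|U|$. This defines $\mathcal T$ and $W_\tau$. The bounds on $F_\tau$ follow from \eqref{eq:cut} and \eqref{eq:w}.

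The values of $\RR_{r,c}$ for the two parts are, up to factors $M^{o(1)}$,
\[
u_1a^rb^{-c}u^{-1}\lessapprox M^{\gamma(T-X)}\qquad\text{and}\qquad|U|(\lambda/a)^r(\mu/b)^{-c}u_1^{-1}\lessapprox M^{\gamma X},
\]
where the upper bounds come from \eqref{eq:clock}. Their product is $\gtrapprox M^{\gamma T}$. So both parts are extremal, and \eqref{eq:rates} determines $a$, $b$ and $u_1$.
\end{proof}

\subsection{Reduction to three Key Lemmas}

The first key lemma produces scales at which the clock is small but positive. The other two bound its growth from below and from above. Their constants depend only on $d,K,r,c$.

\begin{lemma}[Key Lemma I]\label{lem:keyI}
There is $C_*\ge1$ such that, for every $0<\beta<1$, the basic sequence has an extremal subfamily with a marked scale $\rho>\delta$ satisfying $\beta\le X(\rho)\le C_*\beta$.
\end{lemma}

\begin{lemma}[Key Lemma II]\label{lem:keyII}
There is $\epsilon_1>0$ with the following property. Consider an extremal sequence of length $T$ with unit root and marked scales $\rho>\rho^2>\delta$. Suppose that $X(\rho)>0$ and $X(\rho^2)<T$. Then $\nu=0$, and
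\[
X(\rho^2)\ge(1+\epsilon_1)X(\rho).
\]
\end{lemma}

\begin{lemma}[Key Lemma III]\label{lem:keyIII}
There are $C<\infty$ and $\Lambda<2$ with the following property. Consider an extremal sequence of length $T$ with unit root and marked scales $\kappa>\rho>\delta$. Suppose that $\delta\ge\rho^2/\kappa$ and $X(\kappa)>0$.
\begin{enumerate}
\item[(1)] We have $T\le CX(\rho)$.
\item[(2)] If $\nu=0$ and $\rho^{1/2}\le\kappa$ is also a marked scale, then
\[
T-X(\rho)\le\Lambda\big(X(\rho)-X(\rho^{1/2})\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Fix a power of two $k$ with $2k-1>\Lambda k$. Let $n\ge8k$ be a large power of two, and let $\beta$ be small in terms of $n$. Apply Lemma \ref{lem:keyI} with $\beta$, and then with $2C_*\beta$. We obtain scales $\kappa>\rho>\delta$ with
\[
0<X(\kappa)<X(\rho)\le2C_*^2\beta.
\]
Put $\rho_j=\kappa(\rho/\kappa)^j$ for $0\le j\le n$. After passing to a subsequence, the set of $j$ with $\rho_j>\delta$ does not depend on $M$. Mark these scales and write $X_j=X(\rho_j)$. Put $X_j=1$ if $\rho_j\le\delta$.

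Suppose that $1\le j\le n/2$ and $\rho_j>\delta$. Since $\rho_{2j}=\rho_j^2/\kappa$, Lemma \ref{lem:keyIII}(1) gives $X_{2j}\le CX_j$. Here we apply the lemma to the upper part at $\rho_{2j}$, or to the whole sequence if $\rho_{2j}\le\delta$. For small $\beta$, induction over $j=1,2,4,\dots$ shows that $X_n<1$. In particular $\rho_n>\delta$.

Apply Lemma \ref{lem:keyII} to a rescaled lower part at $\rho_i$. Since $X_1>X_0$, we get $\nu=0$. We also get
\begin{equation}\label{eq:grow}
X_{i+2j}-X_i\ge(1+\epsilon_1)(X_{i+j}-X_i)\qquad(j\ge1,\ i+2j\le n),
\end{equation}
which is trivial when the right side vanishes. The case $j=1$ shows inductively that $X_{i+1}>X_i$ for all $i<n$.

Now take the upper part at $\rho_{i+4k-1}$, take a lower part of it at $\rho_i$, and rescale. Lemma \ref{lem:keyIII}(2) applies, with $\kappa$, $\rho^{1/2}$, $\rho$ corresponding to the indices $i+1$, $i+k$, $i+2k$. It gives
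\[
X_{i+4k-1}-X_{i+2k}\le\Lambda(X_{i+2k}-X_{i+k}).
\]
Sum this over $0\le i\le n/2-2k$. On the left, each increment $X_{j+1}-X_j$ with $4k\le j<n/2$ occurs $2k-1$ times. On the right, only increments with $j<n/2$ occur, each at most $k$ times. Hence $(2k-1)(X_{n/2}-X_{4k})\le\Lambda k(X_{n/2}-X_0)$, that is,
\[
X_{n/2}-X_0\le\frac{2k-1}{2k-1-\Lambda k}\,(X_{4k}-X_0).
\]
But \eqref{eq:grow} gives $X_{n/2}-X_0\ge(1+\epsilon_1)^{\log_2(n/8k)}(X_{4k}-X_0)$. Since $X_{4k}>X_0$, this is a contradiction for large $n$.
\end{proof}

\section{Key Lemma I: Proof of Lemma \ref{lem:keyI}}\label{sec:keyI}

Different leaves may reach a given value of $\mathcal N$ at very different scales. We compare them through their common level set.

By the $\epsilon$-net theorem, the leaves whose parents $\tau$ have $\mathcal N(\tau)>M^{1-\beta}$ have complexity $\lessapprox M^\beta$. Since $\gamma>0$, they cannot form an extremal sequence of length $1$, so by pigeonholing we may discard them. For each remaining leaf $\theta$, let $\rho(\theta)\in[2\delta,1/2]$ be the side of its largest ancestor $\tau$ with $\mathcal N(\tau)\le M^{1-\beta}$.

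Order the leaves by decreasing $\rho(\theta)$. Cut them into $O(J)$ consecutive groups, each of which is a single leaf or has weight at most $1/J$. Let $f_k$ be the sum over group $k$. Apply \eqref{eq:hom} to each group, with $S$ equal to its weight. Since $r-c>1$,
\[
\big|\{z\in U:\max_k[f_k]_Q(z)\ge\lambda/4\}\big|\lesssim\frac{D_{r,c}(M)J^{1-r+c}+D_{r,c}(1)}{\RR_{r,c}}\,|U|.
\]
For a suitable $J\approx1$, this set has measure at most $|U|/2$. At every other point of $U$, at least two groups satisfy $[f_k]_Q\gtrsim\lambda/J^2$. So there are groups $k<k'$ that are both extremal of length $1$, with a common level set of measure $\approx|U|$. Let $\rho$ be the smallest value of $\rho(\theta)$ in group $k$.

The $2\rho$-ancestors of group $k'$ have $\mathcal N>M^{1-\beta}$. After pigeonholing as in \eqref{eq:count}, this group therefore has clock value at most $\beta$ at $2\rho$. Apply Lemma \ref{lem:ball}(2) to its upper part at $2\rho$. We obtain a subset $V$ of the common level set with $|V|\approx|U|$ and
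\[
|V+B(0,1/\rho)|\lesssim|V+B(0,1/(2\rho))|\lessapprox M^{(v+\nu)\beta}|U|.
\]

Group $k$, with level set $V$, is still extremal, and its $\rho$-ancestors have $\mathcal N\le M^{1-\beta}$. After pigeonholing, it has clock value $X(\rho)\ge\beta$. Lemma \ref{lem:ball}(1), applied to its upper part at $\rho$, gives
\[
|V+B(0,1/\rho)|\gtrapprox M^{(h+\nu)X(\rho)}|U|.
\]
By \eqref{eq:positive}, the lemma follows with $C_*=(v+\nu)/(h+\nu)$.\qed

\section{Key Lemma II: Proof of Lemma \ref{lem:keyII}}\label{sec:keyII}

\subsection{Localization}

\begin{lemma}\label{lem:density}
Consider an extremal sequence of length $T$ with unit root and leaves of side $\rho^2$. Suppose that $\rho$ is marked and $X:=X(\rho)>0$. Then $\nu=0$, and
\[
|U+B(0,\rho^{-2})|\gtrapprox M^{-m(T-X)}u.
\]
\end{lemma}

\begin{proof}
Take the upper part at $\rho$, and write $F=\sum F_\tau$. Tile $\R^{d+1}$ by cubes $I$ of side $\rho^{-2}$. Let $\phi_I$ be translates and dilates of one Schwartz function, with $|\phi_I|\ge1$ on $3I$ and with Fourier support in a sufficiently small multiple of $B(0,\rho^2)$. Then $F_\tau\phi_I$ is adapted to $\tau$.

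We have $|F|^2\le\rho^{-d}\sum|F_\tau|^2$. By \eqref{eq:w} and $K\ge2d+2$, for $z\in U_1$,
\[
\int_{|y|\ge\rho^{-2}}|F(z-y)|^2w_Q(y)\,dy\lesssim\sum_\tau[F_\tau]_\tau(z)\le\mu_1.
\]
By \eqref{eq:rates}, \eqref{eq:positive} and $X>0$, we have $\mu_1=o(\lambda_1)$. Hence $[F\phi_I]_Q\ge\lambda_1/2$ on $U_1\cap I$.

Suppose that $I$ contains a point $z\in U_1$. Since the leaves have side $\rho^2$, \eqref{eq:lc} gives $\|G_\tau|\phi_I|^2\|_\infty\lesssim G_\tau(z)$. By \eqref{eq:Ftau},
\[
\sum_\tau\|F_\tau\phi_I\|_\infty^2\lesssim b^{-1}G(z)\lesssim\mu_1.
\]
Apply \eqref{eq:hom} to the family $(F_\tau\phi_I)$, with both $S$ and $\mu$ equal to $C\mu_1$. By extremality, $|U_1|\approx M^{\gamma X}\lambda_1^{-r}\mu_1^cu_1$. We obtain
\begin{equation}\label{eq:local}
|U_1\cap I|\lessapprox\mu_1^{r-1-c}\,\frac{|U_1|}{u_1}\sum_\tau\|F_\tau\phi_I\|_2^2.
\end{equation}
Summing over $I$ gives $\mu_1^{r-1-c}\gtrapprox1$. Since $\mu_1\approx M^{-\nu X}$ and $\nu\ge0$, this forces $\nu=0$.

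Next, by \eqref{eq:cut} and Plancherel's theorem,
\[
\sum_\tau\|F_\tau\phi_I\|_2^2\lesssim a^{-1}\sum_\tau\|f_\tau\phi_I\|_2^2\lesssim a^{-1}\sum_\theta\|f_\theta\phi_I\|_2^2\lesssim a^{-1}|I|.
\]
Insert this in \eqref{eq:local}. The cubes $I$ that meet $U_1$ must then have total measure $\gtrapprox au_1\approx M^{-m(T-X)}u$.
\end{proof}

\subsection{Completion of the proof}

Write $X_1=X(\rho)$ and $X_2=X(\rho^2)$. Lemma \ref{lem:density}, applied to the upper part at $\rho^2$, gives $\nu=0$. By \eqref{eq:positive}, $h>0$.

Put $\alpha=M^{-X_2/2}$. As long as some hyperplane meets $\rho^2$-ancestors of total weight greater than $\alpha$, delete these ancestors and their leaves. The deleted ancestors have complexity at most $2/\alpha$. The deleted leaves cannot be extremal of length $T$: by Lemma \ref{lem:split} their upper part would have $\RR_{r,c}\gtrapprox M^{\gamma X_2}$, whereas its complexity forces $\RR_{r,c}\lessapprox M^{\gamma X_2/2}$. So, by pigeonholing, the remaining leaves are extremal, and we keep only those.

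Apply Lemma \ref{lem:split} at $\rho^2$. Since $\nu=0$, we have $a^ru_1\approx M^{\gamma(T-X_2)}u$. By part (3) of that lemma, and since $\|f_\theta\|_{2r}^2\le\pi_\theta u^{1/r}$, Lemma \ref{lem:highlow} applies with $Y\approx au_1^{1/r}$. As $G\le1$, it gives
\[
a\sum_{\tau\in\mathcal T}[F_\tau]_\tau\lesssim\sum_\tau[f_\tau]_\tau\lesssim1+E,\qquad\|E\|_r^r\lessapprox\alpha^{\sigma r}a^ru_1.
\]
By Lemma \ref{lem:ball}(2), after shrinking $U_1$, the left side is $\gtrapprox a$ on $U_1^+=U_1+B(0,\rho^{-2})$. Since $a\approx M^{h(T-X_2)}$ is a positive power of $M$, we have $E\gtrapprox a$ there. Combining this with Lemma \ref{lem:density} for the upper part,
\[
M^{-m(X_2-X_1)}u_1\lessapprox|U_1^+|\lessapprox\alpha^{\sigma r}u_1.
\]
Thus $m(X_2-X_1)\ge\sigma rX_2/2$. In particular $m>0$, and Lemma \ref{lem:keyII} holds with $\epsilon_1=\sigma r/(2m)$.\qed

\section{Key Lemma III: Proof of Lemma \ref{lem:keyIII}}\label{sec:keyIII}

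Put $X=X(\rho)$, and apply Lemma \ref{lem:split} at $\rho$. Fix $\epsilon>0$ and $(r',c')\in\OO$, and set
\[
\chi:=\frac{r'h+c'\nu-v}{r'-1}.
\]
We will find a set $V\subset U_1$ such that
\begin{equation}\label{eq:V}
|V|\gtrapprox M^{-\nu X}|U_1|,\qquad|V+B(0,1/\rho)|\lessapprox M^{-\chi(T-X)+C(\nu X+\epsilon)}u_1,
\end{equation}
where $C$ depends only on $r'$ and $c$.

\subsection{A transversal cap}

For a $\kappa$-ancestor $\Delta$, let $F_\Delta=\sum_{\tau\subset\Delta}F_\tau$. By \eqref{eq:clock}, this sum has complexity $\lessapprox M^{X-X(\kappa)}$. Apply \eqref{eq:hom} with $S=\pi_\Delta$ and sum over $\Delta$. The part of $U_1$ where
\[
\max_\Delta[F_\Delta]_Q\ge(2\cdot3^d)^{-2}\lambda_1
\]
has measure $\lessapprox M^{-\gamma X(\kappa)}|U_1|=o(|U_1|)$. We remove it.

Put $g_\tau=\one_{W_\tau}*w_\tau$, so that $0\le g_\tau\le1$ and $\int g_\tau\sim u_1$. By Lemma \ref{lem:ball}(2) and \eqref{eq:Ftau}, we have $\sum\pi_\tau g_\tau\gtrapprox M^{-\nu X}$ on half of what remains. By averaging, there are $\tau_0\in\mathcal T$ and a subset $V_0$ of this half such that
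\begin{equation}\label{eq:V0}
|V_0|\gtrapprox M^{-\nu X}|U_1|,\qquad g_{\tau_0}\gtrapprox M^{-\nu X}\ \text{ on }V_0.
\end{equation}
Let $\mathcal T'$ consist of the $\tau\in\mathcal T$ whose $\kappa$-ancestor does not touch that of $\tau_0$. This omits at most $3^d$ of the sums $F_\Delta$. Therefore
\begin{equation}\label{eq:far}
\Big[\sum_{\tau\in\mathcal T'}F_\tau\Big]_Q\ge\frac{\lambda_1}4\ \text{ on }V_0,\qquad|\xi_\tau-\xi_{\tau_0}|\ge\kappa\ \text{ for }\tau\in\mathcal T'.
\end{equation}

\subsection{Sparseness along segments}

Fix $\tau\in\mathcal T'$, and let $\omega$ be the unit vector in the direction of $\xi_\tau-\xi_{\tau_0}$. Cut the lines parallel to $(\omega,0)$ into segments of length $1/\delta$, at the hyperplanes $x\cdot\omega\in\delta^{-1}\Z$. For $s>0$, let $\Omega_s$ be the union of the segments in which $W_\tau$ has linear density at least $s$. We claim that
\begin{equation}\label{eq:segments}
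|\Omega_s|\lesssim(sa)^{-r'}b^{c'}u.
\end{equation}

Take a Schwartz function $\phi\ge\one_{[-1,1]}$ on $\R$ with compact Fourier support, and put
\[
\mathcal Ag(z):=\int_\R g\big(z+y\delta^{-1}(\omega,0)\big)\phi(y)\,dy.
\]
Let $f_{\tau,j}$ be the sum of the $f_\theta$ with $\theta\subset\tau$ and $\lfloor\xi_\theta\cdot\omega/\delta\rfloor=j$. Then $\mathcal A(f_{\tau,j}\overline{f_{\tau,j'}})=0$ unless $|j-j'|\lesssim1$, so
\[
\mathcal A[f_\tau]_\tau\lesssim\sum_j\mathcal A[f_{\tau,j}]_\tau.
\]
Lemma \ref{lem:slab} applies to each $f_{\tau,j}$, and $\mathcal A(G_\tau*w_\tau)\lesssim G_\tau$ by \eqref{eq:lc} and \eqref{eq:w}. So \eqref{eq:slablevel} applies to $H=\pi_\tau^{-1}\mathcal A[f_\tau]_\tau$, with square function $\pi_\tau^{-1}G_\tau$. On $\Omega_s$ we have $H\gtrsim sa$. Each segment of $\Omega_s$ meets $W_\tau$, so \eqref{eq:lc} also gives $\pi_\tau^{-1}G_\tau\lesssim b$ there. This proves \eqref{eq:segments}.

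Summing over dyadic densities gives
\[
|W_\tau\cap\Omega_s|\lesssim\sum_{j\ge0}2^js\,|\Omega_{2^js}|\lesssim s^{1-r'}a^{-r'}b^{c'}u\approx\big(s^{-1}M^{-\chi(T-X)}\big)^{r'-1}u_1.
\]
Choose
\[
s:=M^{-\chi(T-X)+(\nu X+\epsilon)/(r'-1)},\qquad W_\tau':=W_\tau\setminus\Omega_s,\qquad W_\tau'':=W_\tau\cap\Omega_s.
\]
Then $|W_\tau''|\lessapprox M^{-\nu X-\epsilon}u_1$. Write $F_\tau=F_\tau'+F_\tau''$ for the corresponding decomposition of the cutoff, and let $F'$, $F''$ be the sums over $\mathcal T'$. Both pieces are bounded pointwise by $|F_\tau|$, and $\sum\|F_\tau''\|_2^2\lessapprox M^{-\nu X-\epsilon}u_1$ by \eqref{eq:cut}.

By \eqref{eq:hom} and the extremality of the upper part, each of the sets
\[
U_1\cap\Big\{[F'']_Q\ge\frac{\lambda_1}{16}\Big\},\qquad\Big\{[F']_Q\ge\frac{\lambda_1}{16},\ \sum_{\tau\in\mathcal T'}[F_\tau']_\tau\le M^{-(\nu X+\epsilon)/c}\mu_1\Big\}
\]
has measure $\lessapprox M^{-\nu X-\epsilon}|U_1|$, which is $o(|V_0|)$. Let $V$ be $V_0$ with these two sets removed. Then $V$ satisfies the first inequality in \eqref{eq:V}. By \eqref{eq:far}, $[F']_Q\ge\lambda_1/16$ on $V$, so the square function of $F'$ exceeds $M^{-(\nu X+\epsilon)/c}\mu_1$ there. Put $g_\tau'=\one_{W_\tau'}*w_\tau$. By \eqref{eq:cut}, \eqref{eq:V0} and \eqref{eq:lc},
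\begin{equation}\label{eq:overlap}
g_{\tau_0}\sum_{\tau\in\mathcal T'}\pi_\tau g_\tau'\gtrapprox M^{-C(\nu X+\epsilon)}\quad\text{on }V+B(0,1/\rho).
\end{equation}

\subsection{Completion of the proof}

Let $\mathbf v_\tau=(-2\xi_\tau,1)$. For $|t|\le\rho^{-2}$ and $\tau\in\mathcal T'$, \eqref{eq:lc} gives
\[
g_{\tau_0}(z+t\mathbf v_{\tau_0})\sim g_{\tau_0}(z),\qquad g_\tau'(z+t\mathbf v_{\tau_0})\sim g_\tau'\big(z+2t(\xi_\tau-\xi_{\tau_0},0)\big).
\]
As $t$ varies, the last point traces a segment parallel to $(\omega,0)$, of length at least $\kappa\rho^{-2}\ge1/\delta$. The set $W_\tau'$ has density $O(s)$ in every such segment. Hence the average of $g_\tau'$ over every such segment is $O(s)$. Translating by $t\mathbf v_{\tau_0}$ and averaging in $t$, we conclude that
\[
\int g_{\tau_0}g_\tau'\lesssim s\int g_{\tau_0}\lesssim su_1.
\]
Integrating \eqref{eq:overlap} now gives the second inequality in \eqref{eq:V}.

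To prove (1), take $(r',c')=(r,c)$, so that $\chi=\gamma/(r-1)>0$. By \eqref{eq:rates} and \eqref{eq:V}, $|V|\gtrapprox M^{-(v+\nu)X}u_1$. Comparing this with the upper bound in \eqref{eq:V} and letting $\epsilon\to0$ gives $T-X\le CX$.

To prove (2), suppose that $\nu=0$. Then $|V|\approx|U_1|$, so the upper part with level set $V$ is extremal. Since $X(\rho^{1/2})\ge X(\kappa)>0$, Lemma \ref{lem:density} gives
\[
|V+B(0,1/\rho)|\gtrapprox M^{-m(X-X(\rho^{1/2}))}u_1.
\]
Comparing with \eqref{eq:V} and letting $\epsilon\to0$, we get $\chi(T-X)\le m(X-X(\rho^{1/2}))$. Define $r'$ by
\[
\frac1{r'-1}=\frac1{r-1}-\frac12.
\]
The hypothesis $r<r_d$ says exactly that the right side exceeds $(d-1)/2$. Thus $1<r'<r_{d-1}$, and $(r',c')\in\OO$ for small $c'>0$. Since $\gamma=(r-1)h-m$,
\[
\chi=h-\frac m{r'-1}=\frac\gamma{r-1}+\frac m2.
\]
Therefore (2) holds with $\Lambda=m/\chi<2$. This proves Lemma \ref{lem:keyIII} and completes the proof of Theorem \ref{thm:main}.\qed

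\end{document}
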